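# Minimal surfaces of arbitrarily large index and genus in every closed three-manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed Riemannian three-manifold contains connected, closed, embedded minimal surfaces of arbitrarily large Morse index and genus. No curvature, genericity or analyticity assumption is made. More precisely, for every large $p$ there is an embedded minimal surface of area $O(p^{1/3})$ whose index plus nullity is at least $p-O(p^{1/3})$. The proof adds to the Allen–Cahn energy a small nonlocal attraction of low rank, which removes multiplicity along degenerate stable surfaces.

## 1. Introduction

Throughout, $(M,g)$ is a closed connected three-manifold with a smooth metric. A *minimal surface* is smooth, closed and embedded, but may be disconnected or one-sided. We write $|\Sigma|$, $\operatorname{ind}\Sigma$ and $\operatorname{nul}\Sigma$ for its area, Morse index and nullity, and put $b(\Sigma)=\dim H_1(\Sigma;\mathbb Z_2)$. For a connected surface, $b$ is twice the genus in the orientable case and the number of cross-caps otherwise.

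### Previous results

Li and Zhou [LZ] proved that $M$ contains minimal surfaces of arbitrarily large index if $g$ is bumpy and has positive Ricci curvature. Their finiteness theorem was extended to bumpy metrics of positive scalar curvature in [CKM, Car]. The strongest later results that I know are the following.

* **Bumpy or generic metrics.** Chodosh and Mantoulidis [CM] produced surfaces of index $p$, area comparable to $p^{1/3}$, and genus at least $p/6-O(p^{1/3})$. The index and area statements hold in dimensions 3 to 7 by Marques–Neves [MN] and Zhou [Zh]; see [L+] for a recent Allen–Cahn proof. Y. Li [Li] obtained connected hypersurfaces of large area and index. Chu and Stern [CS] obtained, generically, surfaces of bounded area and unbounded genus.
* **Positive Ricci curvature.** Here [CM] gives surfaces of area comparable to $p^{1/3}$ with $\operatorname{ind}\le p\le\operatorname{ind}+\operatorname{nul}$.
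* **Positive scalar curvature.** Stevens and Sun [SS] proved that the index is unbounded under an additional hypothesis, for example that $g$ is analytic or that $M$ is foliated by minimal surfaces. Their method is obstructed by certain Cantor families of stable surfaces.
* **Arbitrary metrics.** Song [So1] proved that there are infinitely many minimal surfaces. His theorem gives no lower bound on their index or genus.

### New results

**Theorem A.** *For every $(M,g)$ there are $c,A_0>0$ such that, for every $A\ge A_0$, there is a connected minimal surface $\Sigma\subset M$ with*
$$|\Sigma|\le A,\qquad \operatorname{ind}\Sigma\ge cA^2,\qquad b(\Sigma)\ge cA^2|\Sigma| .$$
*In particular, every closed Riemannian three-manifold contains a sequence of connected embedded minimal surfaces whose index and genus both tend to infinity.*

This removes both hypotheses from the theorem of Li and Zhou and makes it quantitative. It is deduced from the next statement.

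**Theorem B.** *For every $(M,g)$ there is $C>0$ such that, for every large integer $p$, there is a minimal surface $\Sigma_p$ with*
$$|\Sigma_p|\le Cp^{1/3},\qquad \operatorname{ind}\Sigma_p+\operatorname{nul}\Sigma_p\ge p-Cp^{1/3},\qquad b(\Sigma_p)\ge p/C .$$

A recent preprint of Caniato [Can] proves that $b\le C(\operatorname{ind}+\text{area})$ for all minimal surfaces in $(M,g)$. With this inequality, Theorem B gives $\operatorname{ind}\Sigma_p\ge c'p$, and the surface in Theorem A has index at least $c'A^2|\Sigma|$. The linear index growth that Marques and Neves predicted for generic metrics therefore holds, as a lower bound, for all metrics. Theorems A and B do not use [Can].

### Method

The obstacle is that min-max surfaces can have multiplicity along degenerate stable surfaces, as Wang and Zhou showed [WZ]. If one approximates $g$ by bumpy metrics, all the index may be lost in small necks that collapse in the limit. We make two different perturbations.

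The first flattens the area profile near degenerate stable surfaces, so that they lie in intervals of minimal leaves. A height estimate shows that this creates no necks. The second makes the leaves attract one another. Each leaf then sits in a potential well of its own making and is strictly stable. The attraction has rank $O(p^{1/3})$, so it accounts for only $O(p^{1/3})$ of the $p$ min-max directions. The other directions belong to components lying where the metric has not been changed.

Perturbing the functional to remove multiplicity is an idea of Zhou [Zh]. Nonlocal terms depending on the enclosed volume appear in [MZ]. Necks near a degenerate stable hypersurface are excluded, for special metrics, in [WZ]. Lemma 5.1 below is in the spirit of Almgren's height bound for stationary varifolds.

## 2. Preliminaries

For a connected minimal surface $\Sigma$, let $\hat\Sigma$ be $\Sigma$ if it is two-sided, and its two-sided double cover otherwise. Let $\mathcal L=\Delta+|\mathrm{II}|^2+\operatorname{Ric}(\nu,\nu)$ be the Jacobi operator. Call $\Sigma$ **neutral** if the lowest eigenvalue of $-\mathcal L$ on $\hat\Sigma$ is zero. Equivalently, $\hat\Sigma$ has a positive Jacobi field.

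By the monotonicity formula there is $a_0=a_0(M,g)>0$ such that every nonempty minimal surface for a metric $e^\varphi g$ with $\|\varphi\|_{C^2}\le1$ has area at least $a_0$. We also use the fact that two distinct connected minimal surfaces that meet are transverse at some point [CoM, Chapter 7].

A **minimal cycle** is a measure $\mu=\sum_j m_j\,\mathcal H^2\llcorner\Sigma_j$, where the $m_j$ are positive integers and the $\Sigma_j$ are finitely many disjoint connected minimal surfaces. We call the $\Sigma_j$ its components, and we allow $\mu=0$. The index and nullity of $\mu$ are those of its support. We write $\mu(f)=\int f\,d\mu$.

**Lemma 2.1** (Sharp [Sh]). *Let smooth metrics $g_i$ converge in $C^2$ to a smooth metric $g_\infty$. Let $\mu_i$ be $g_i$-minimal cycles of bounded mass and index at most $I$. A subsequence converges weakly to a $g_\infty$-minimal cycle $\mu$ of index at most $I$. The components of $\mu_i$ can be labelled so that each converges in Hausdorff distance to a component of $\mu$, and every component of $\mu$ arises in this way.*

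We recall why $C^2$ convergence of the metrics is enough. Away from at most $I$ points, the surfaces are stable in small balls. Schoen's curvature estimate ([Sc], [CoM, Corollary 2.11]) depends only on bounds for the sectional curvature and injectivity radius. With Schauder estimates it gives graphical $C^2$ convergence away from these points. The second variation passes to the limit, so the limit has index at most $I$. It is therefore stable in a punctured neighbourhood of each exceptional point. Removing these singularities involves only the smooth metric $g_\infty$ (see [Sh] or [LZ, §2]). Monotonicity gives the Hausdorff convergence and excludes concentration of mass.

**Lemma 2.2.** *A sequence of neutral surfaces $\Gamma_i\subset(M,g)$ of bounded area has a subsequence converging to a neutral surface $\Gamma$. For large $i$ in this subsequence, $\hat\Gamma_i$ is the normal graph over $\hat\Gamma$ of a function that tends smoothly to zero.*

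*Proof.* Schoen's estimate on $\hat\Gamma_i$ gives smooth subsequential convergence, possibly with multiplicity, to a connected minimal surface $\Gamma$. Lift to the cover $\hat\Gamma\times(-r,r)$ of a tubular neighbourhood of $\Gamma$. The sheets are ordered by height, so each component of the lift is a single graph, and it is a copy of $\hat\Gamma_i$. The lowest eigenvalue passes to the limit. ∎

### The Allen–Cahn energy

Let $W(u)=(1-u^2)^2/4$ and $h_0=\int_{-1}^1\sqrt{2W}$. For $u\in H^1(M)$ put
$$E_{\varepsilon,g}(u)=\frac1{h_0}\int_M\Big(\frac\varepsilon2|\nabla u|^2+\frac{W(u)}\varepsilon\Big)dv_g .$$
This functional is smooth and satisfies the Palais–Smale condition. Its critical points are smooth and satisfy $|u|\le 1$.

**Theorem 2.3** (Gaspar–Guaraco [GG]). *There is $C_1=C_1(M,g)$ with the following property. For each $p\ge1$ and all sufficiently small $\varepsilon$, there is a compact symmetric set $B\subset H^1(M)\setminus\{0\}$ with $\sup_BE_{\varepsilon,g}\le C_1p^{1/3}$ and $\lambda^p\neq0$. Here $\lambda\in \check H^1(B/\pm;\mathbb Z_2)$ is the class of the double cover $B\to B/\pm$.*

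**Theorem 2.4.** *Let $g_i\to g_\infty$ smoothly and $\varepsilon_i\to0$. Let $u_i$ be critical points of $E_{\varepsilon_i,g_i}$ with bounded energy and index at most $I$. Along a subsequence the following hold.*

(a) *The energy measures converge to a $g_\infty$-minimal cycle $\mu$ of index at most $I$. The gradient part and the potential part each converge to $\mu/2$* [HT, TW, Gu, Ga].

(b) *Every component of $\mu$ that is not neutral is two-sided and has multiplicity one* [CM, Theorem 4.1].

(c) *If all components have multiplicity one, then $\operatorname{ind}u_i+\operatorname{nul}u_i\le\operatorname{ind}\mu+\operatorname{nul}\mu$ for large $i$* [CM, Theorem 5.11].

If $\mu=0$, then $u_i=\pm1$ for large $i$, and (c) is trivial.

**Remark 2.5.** The references state these results for a fixed metric. We use them for a convergent sequence in a finite-dimensional family of smooth conformal metrics. The same proofs apply, for the following reasons.

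* The monotonicity, curvature, sheet separation and barrier estimates are local estimates for a single solution. Their constants depend on the metric only through bounds on its derivatives in a fixed atlas. The blow-up arguments that prove them already involve varying metrics.
* The index bound in (a) comes from passing to the limit in the second inner variation. Its integrand depends continuously on the 2-jet of the metric.
* The Jacobi field in (b) is the normalized limit of the height difference between two sheets of $\{u_i=0\}$. Both sheets satisfy equations in the same metric $g_i$. So the equation for their difference has no source term of size $|g_i-g_\infty|$.
* The proof of (c) compares the second variation at $u_i$ with the index form of the nodal set of $u_i$. It then uses the convergence of that form to the index form of the limit.

In particular, no rate of convergence of $g_i$ is needed.

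### Index and topology

There is $C=C(M,g)$ such that every connected minimal surface satisfies
$$\operatorname{ind}\Sigma+\operatorname{nul}\Sigma\le C\big(|\Sigma|+b(\Sigma)\big),\tag{2.1}$$
$$b(\Sigma)\le C\,|\Sigma|\,(1+\operatorname{ind}\Sigma).\tag{2.2}$$
The first inequality is due to Ejiri and Micallef [EM, Theorem 4.3], applied to the oriented double cover if necessary. The second is due to Song [So2, Theorem 1].

**Convention.** In Sections 3–7 we fix $p$ and set
$$A=4C_1p^{1/3}.$$
In those sections, constants other than $C_1$ and $a_0$ may depend on $p$ and on the auxiliary choices made.

## 3. Min-max with a nonlocal term

The next proposition produces critical points of the functional $\mu\mapsto\mu(M)+\Theta(\mu(f))$, in a form that keeps the equation Riemannian.

**Proposition 3.1.** *For each $k$ there is $\eta=\eta(k,A)>0$ with the following property. Let $f=(f_1,\dots,f_k)$ be smooth functions on $M$ with $|f_i|\le2$. Let $\Theta\in C^\infty(\mathbb R^k)$ have $C^2$ norm at most $\eta$ on $Q=[-20A,20A]^k$. Then there are $s\in\mathbb R^k$ and a minimal cycle $\mu$ for the metric $e^{s\cdot f}g$ such that*
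$$\mu(M)\le A,\qquad \operatorname{ind}\mu\le p+k,\qquad s=\nabla\Theta(\mu(f)).$$
*If no component of $\mu$ is neutral for this metric, and $D^2\Theta$ has rank at most $r$ near $\mu(f)$, then*
$$\operatorname{ind}\mu+\operatorname{nul}\mu\ge p-r .$$

*Proof.* Fix a small $\varepsilon$ and write $E=E_{\varepsilon,g}$. Put
$$\mathcal E(u,s)=E_{\varepsilon,e^{s\cdot f}g}(u)=\frac1{h_0}\int_M\Big(e^{s\cdot f/2}\,\frac\varepsilon2|\nabla u|^2+e^{3s\cdot f/2}\,\frac{W(u)}\varepsilon\Big)dv_g .$$
Let $\mathcal U=\{E<A\}$. For small $\varepsilon$ this set does not contain $0$.

*The functional.* For $u\in\mathcal U$ and $\sum|s_i|\le\frac12$ we have $\partial_s\mathcal E\in Q$ and $|\partial_s^2\mathcal E|\le C(k)A$. If $\eta$ is small, the contraction principle and the implicit function theorem give unique smooth even functions $s(u)$ and $y(u)$ on $\mathcal U$ with
$$s=\nabla\Theta(y),\qquad y=\partial_s\mathcal E(u,s).$$
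They satisfy $|s(u)|\le C(k)\eta$. Define
$$F(u)=\mathcal E(u,s(u))-s(u)\cdot y(u)+\Theta(y(u)).$$
Choose $\eta$ so small that $|F-E|\le A/12$ and $\mathcal E(u,s(u))\le\frac43E(u)$ on $\mathcal U$. This choice depends only on $k$ and $A$.

In the derivative of $F$, the terms containing $ds$ and $dy$ cancel. Hence
$$dF(u)=\partial_u\mathcal E(u,s(u)).$$
Since $ds=D^2\Theta(y)\,dy$, differentiating again gives
$$\operatorname{rank}\big(d^2F(u)-\partial_u^2\mathcal E(u,s(u))\big)\le\operatorname{rank}D^2\Theta(y(u)).\tag{3.1}$$
In particular, the Hessians of $F$ are Fredholm and have finite index.

The set $\{F\le 2A/3\}$ lies in $\{E\le3A/4\}$, so it is closed and bounded in $H^1$. On it $F$ satisfies the Palais–Smale condition. Indeed, along a Palais–Smale sequence we may assume that $s(u_n)\to s$, and the sequence is then Palais–Smale for $\mathcal E(\cdot,s)$.

*A critical point.* We claim that $F$ has a critical point $u$ with $F(u)\le2A/3$ and
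$$\operatorname{ind}_Fu\le p\le\operatorname{ind}_Fu+\operatorname{nul}_Fu.\tag{3.2}$$
Suppose not. Then at each point of the compact critical set in $\{F\le 2A/3\}$, either $\operatorname{ind}>p$ or $\operatorname{ind}+\operatorname{nul}<p$. Both conditions are open conditions on the Hessian. Apply the Marino–Prodi perturbation theorem [MP] on the Hilbert manifold $\mathcal U/\pm$. It gives a $C^2$-close function $F'$ which, below the level $3A/5$, is Morse, satisfies the Palais–Smale condition, and has no critical point of index $p$.

For a regular value $a$ near $A/2$, the set $\{F'\le a\}$ then has the homotopy type of a CW complex without $p$-cells. But it contains $B/\pm$, where $B$ is given by Theorem 2.3. So the $p$-th power of the class of the double cover is nonzero on it. This contradiction proves the claim.

*The limit.* Take $\varepsilon_i\to0$ and such critical points $u_i$, with $s_i=s(u_i)\to s$. Each $u_i$ is an Allen–Cahn critical point for $e^{s_i\cdot f}g$, with energy at most $A$. By (3.1) and (3.2) its index is at most $p+k$. Let $\mu$ be the limit from Theorem 2.4(a). Differentiating $\mathcal E$ in $s$ and using equipartition gives
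$$y(u_i)\to\big(\tfrac12\cdot\tfrac12+\tfrac32\cdot\tfrac12\big)\mu(f)=\mu(f).$$
Hence $s=\nabla\Theta(\mu(f))$.

Under the additional hypotheses, (3.1) and (3.2) show that the Allen–Cahn index plus nullity of $u_i$ is at least $p-r$ for large $i$. Theorem 2.4(b) and (c) finish the proof. ∎

## 4. Plateaus and slabs

Let $\Gamma$ be neutral, with positive Jacobi field $\phi$ on $\hat\Gamma$. We recall the standard local foliation (compare [BBN, So1]). Let $H(v)$ be the mean curvature of the normal graph of $v$ over $\hat\Gamma$. The map
$$(v,h)\mapsto\Big(H(v)-h,\ \int_{\hat\Gamma} v\phi\Big)$$
from $C^{2,\beta}\times\mathbb R$ to $C^{0,\beta}\times\mathbb R$ has invertible derivative at $(0,0)$. So there are graphs $v_t$ of constant mean curvature $h(t)$ with $\int v_t\phi=t$, and *every* small graph of constant mean curvature is one of them. At $t=0$ the function $\partial_tv_t$ is a positive multiple of $\phi$, so these graphs form a foliation. If $\Gamma$ is one-sided, uniqueness shows that the deck involution exchanges the leaves $t$ and $-t$.

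Let $\mathcal N$ be the set of neutral surfaces with $|\hat\Gamma|\le2A$, with the Hausdorff topology. By Lemma 2.2 it is compact, and the members of $\mathcal N$ near $\Gamma$ are leaves of the local foliation of $\Gamma$. Thus, near $\Gamma$, the space $\mathcal N$ is a closed subset of an interval, or of a half-interval if $\Gamma$ is one-sided.

A **plateau** is a connected component $\mathcal P$ of $\mathcal N$. The part of $\mathcal N$ lying between two gaps in a chart is open and closed. It follows that a plateau is a point, an arc or a circle, and that one-sided members occur only as endpoints. We write $P\subset M$ for the union of the members of $\mathcal P$.

**Lemma 4.1.** *Distinct members of a plateau $\mathcal P$ are disjoint. A connected minimal surface $\Sigma\notin\mathcal P$ that misses one member of $\mathcal P$ misses $P$. If two different plateaus have a pair of disjoint members, then their unions are disjoint.*

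*Proof.* Let $\Sigma$ be any connected minimal surface, and consider the set of $\Gamma\in\mathcal P\setminus\{\Sigma\}$ that meet $\Sigma$. This set is open, because a transverse intersection persists. It is also closed in $\mathcal P$: if $\Sigma\in\mathcal P$, the nearby members are leaves of its local foliation and miss it. So the set is empty or is all of $\mathcal P$. This proves the first two statements. The third follows by applying the second twice. ∎

By Lemma 4.1 and local uniqueness, the local foliations fit together along $P$. Add thin collars from the local foliations at the ends of $\mathcal P$. This gives an open set $U\supset P$, as close to $P$ as we wish, foliated by closed surfaces of constant mean curvature. We call $U$ a **slab** around $\mathcal P$.

Unfold the space of leaves and use the flow normal to the leaves. This gives a covering $\pi:\hat\Gamma\times I\to U$, with $I$ an open interval, such that
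$$\pi^*g=\rho^2dt^2+\gamma_t,\qquad\rho>0.$$
The leaf $\Gamma_t=\pi(\hat\Gamma\times\{t\})$ has constant mean curvature $h(t)=\operatorname{div}(\rho^{-1}\partial_t)$. The plateau consists of the leaves over a connected component $T$ of $\{h=0\}$. There are two types of slab.

* **Type I.** The interval $I$ is bounded and $T$ is compact. The deck group is trivial, or it has order two and acts on $t$ by $t\mapsto-t$. In the second case $h$ is odd.
* **Type II.** The plateau is a circle, or an arc with two one-sided ends. Then $U=M$, $I=T=\mathbb R$ and $h\equiv0$. We normalize $t$ so that the deck transformations act by maps $t\mapsto\pm t+2\pi n$.

On a minimal leaf we have $-\mathcal L\rho=h'(t)$. Pairing this with the first eigenfunction shows that
$$\Gamma_t\text{ is neutral}\iff h(t)=h'(t)=0.$$
By Lemma 2.2 and local uniqueness, a neutral surface of area at most $A$ that is sufficiently close to a neutral leaf is itself a leaf.

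A **marking** of a type I slab is a compact interval $I'\subset I$ containing $T$, with $h\ne0$ at both endpoints. We take $I'$ symmetric if the deck group is nontrivial. Since $T$ is a component of $\{h=0\}$, there are markings arbitrarily close to $T$. Put
$$Z=\{t\in I':h(t)=h'(t)=0\}.$$
In type II put $Z=\mathbb R$. We call the leaves over $Z$ the **marked leaves**.

Let $S\subset U$ be a closed connected surface, assumed close to a leaf in type II. A component $\tilde S$ of $\pi^{-1}(S)$ is compact and covers $S$ at most twice. Its **range** is $R(S)=t(\tilde S)=[t_1,t_2]$, and its **height** is $\omega(S)=t_2-t_1$. If surfaces converge to a leaf in Hausdorff distance, their heights tend to zero. We use the maximum principle in the following form.

> **(MP)** Suppose that $S$ is minimal for some metric. In that metric, the mean curvature of the leaf $t_2$ is $\le0$ where it touches $\tilde S$, and that of the leaf $t_1$ is $\ge0$ where it touches $\tilde S$. If either leaf is minimal, then $S$ is that leaf.

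## 5. Flattening without creating necks

**Lemma 5.1** (height estimate). *Fix a slab and a compact interval $I''\subset I$. There are $C,\omega_0>0$ with the following property. Let $\|\varphi\|_{C^2}\le1$, and let $S$ be connected and minimal for $e^\varphi g$, with area at most $A$, $R(S)\subset I''$ and $\omega=\omega(S)\le\omega_0$. Suppose that the leaves over $R(S)$ have mean curvature $|H|\le\kappa$ in this metric. Then*
$$\omega^{5/4}\le C\kappa .$$

*Proof.* Assume that $\omega>0$, and work on $\tilde S$ in the metric $e^\varphi g$. This metric again has the form $\rho^2dt^2+\gamma_t$. Let $\nu=\rho^{-1}\partial_t$. Write a unit normal of $\tilde S$ as $n=\cos\theta\,\nu+\sin\theta\,e$, where $e$ is a unit vector tangent to the leaf. Then $\sin^2\theta=\rho^2|\nabla^St|^2$.

Let $G$ be half the Lie derivative of the metric along $\partial_t$. It is bounded, $G(\nu,e)=0$, and $\operatorname{tr}G-G(\nu,\nu)=\rho H$. Hence
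$$\operatorname{div}_S\partial_t=\operatorname{tr}G-G(n,n)=\rho H+\sin^2\theta\,\big(G(\nu,\nu)-G(e,e)\big).$$
The first variation along $(t-t_1)\partial_t$ gives
$$0=\int_{\tilde S}\sin^2\theta+(t-t_1)\big(\rho H+O(\sin^2\theta)\big).$$
For small $\omega_0$ the last term can be absorbed, and we get
$$\int_{\tilde S}|\nabla^St|^2\le C\omega\kappa.\tag{5.1}$$

For a lower bound, embed $(M,g)$ isometrically in a Euclidean space. There $\tilde S$ is immersed with uniformly bounded mean curvature. By the Michael–Simon inequality [MS], there is $a_1>0$ such that $\|v\|_{L^2}\le C\|\nabla v\|_{L^1}$ whenever $v$ is Lipschitz and $\{v\neq0\}$ has area at most $a_1$. Applying this to $v^8$ and using Hölder's inequality gives
$$\|v\|_{L^{16}}\le C\|\nabla v\|_{L^2}$$
for such $v$.

Divide $R(S)$ into $m=\lceil2A/a_1\rceil$ equal intervals. Over the interior of one of them, $\tilde S$ has area at most $a_1$. Let $t_*$ be its midpoint, and take $v=\big(\frac{\omega}{2m}-|t-t_*|\big)_+$. Since $\tilde S$ is connected, it has a point with $t=t_*$. By monotonicity at that point, $v\ge\omega/(4m)$ on a set of area at least $c\omega^2$. Therefore $\|v\|_{L^{16}}\ge c\omega^{9/8}$, and (5.1) gives $\omega^{9/4}\le C\omega\kappa$. ∎

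Now fix a marked slab of type I. Consider small $\delta>0$ for which $\pm\delta^2$ are regular values of $h$. By Sard's theorem there are arbitrarily small such $\delta$, and we use no others.

Let $J_\delta\subset I'$ be the union of the components of $\{|h|<\delta\}$ that meet $Z$. For $z\in Z$ we have $|h(t)|\le C|t-z|^2$. So each of these components has length at least $c\delta^{1/2}$, and there are finitely many of them. Taylor's formula on a subinterval of length $c\delta^{1/2}/2$ gives
$$|h'|\le C\delta^{1/2}\quad\text{on }\overline{J_\delta}.\tag{5.2}$$
Put $D_\delta=\pi(\hat\Gamma\times\overline{J_\delta})$. By (5.2), as $\delta\to0$ the compact sets $D_\delta$ decrease to the union of the marked leaves.

The set $J_\delta\cap\{|h|\le\delta^2\}$ is a finite union of disjoint compact intervals of positive length. We call these the **flat intervals**.

**Lemma 5.2** (flattening). *There are $C,\omega_1>0$ such that, for small $\delta$, there is $\varphi_\delta\in C^\infty(M)$ supported in $D_\delta$ with*
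$$\|\varphi_\delta\|_{C^0}\le C\delta^2,\qquad\|\varphi_\delta\|_{C^2}\le C\delta^{1/2},$$
*and with the following properties.*

(a) *In the metric $e^{\varphi_\delta}g$, the leaves over flat intervals are minimal. On every other leaf the mean curvature has the same sign as $h(t)$. On all leaves its absolute value is at most $2|h(t)|$.*

(b) *Let $S\subset U$ be connected and minimal for $g$ or for $e^{\varphi_\delta}g$. Suppose that $S$ has area at most $A$, meets $D_\delta$, and has $\omega(S)\le\omega_1$. Then $R(S)$ lies in a flat interval. If the metric is $e^{\varphi_\delta}g$, then $S$ is a leaf.*

*Proof.* (a) Fix a smooth odd function $\beta$ with $\beta(y)=y$ on $[0,1]$, $0\le\beta(y)<y$ for $y>1$, and $\beta(y)=0$ for $y\ge2$.

Let $J$ be a component of $J_\delta$. By (5.2), $|h|\ge\delta/2$ within distance $c\delta^{1/2}$ of the ends of $J$. Choose a cutoff $\zeta\in C_c^\infty(J)$ equal to $1$ outside these end zones, with $|\zeta'|\le C\delta^{-1/2}$ and $|\zeta''|\le C\delta^{-1}$. Pick $z\in J$, and over $J$ put
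$$\varphi_\delta(x,t)=-\zeta(t)\int_z^t\rho(x,r)\,\delta^2\beta\big(h(r)/\delta^2\big)\,dr .$$
If the deck group is nontrivial, make these choices symmetrically, taking $z=0$ and $\zeta$ even when $0\in J$. Since $h$ and $\beta$ are odd, $\varphi_\delta$ descends to $U$.

The integral and its derivatives up to order two are $O(\delta^2)$, except for the second $t$-derivative. That derivative is $O(\delta^{1/2})$ by (5.2). The stated bounds follow.

The new mean curvature of the leaves is
$$e^{-\varphi_\delta/2}\big(h+\rho^{-1}\partial_t\varphi_\delta\big).$$
Outside the end zones, the bracket equals $h-\delta^2\beta(h/\delta^2)$. In the end zones it equals $h+O(\delta^{3/2})$, while $|h|\ge\delta/2$. This proves (a).

(b) If $S$ is a leaf, the claim follows from (a). Suppose instead that $\omega=\omega(S)>0$. By (a) and (MP), $h(t_1)>0>h(t_2)$, so $h$ has a zero in $R(S)$. Since $R(S)$ meets $\overline{J_\delta}$, inequality (5.2) gives
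$$\sup_{R(S)}|h|\le C\omega\,(\delta^{1/2}+\omega).$$
Lemma 5.1 now yields $\omega^{1/4}\le C(\delta^{1/2}+\omega)$. If $\omega_1$ is small, this forces $\omega\le C\delta^2$. Hence
$$\sup_{R(S)}|h|\le C\delta^{5/2}<\delta^2 ,$$
and $R(S)$ lies in a flat interval. In the metric $e^{\varphi_\delta}g$ all leaves over that interval are minimal, so (MP) shows that $S$ is a leaf. ∎

In type II we put $\varphi_\delta=0$ and $D_\delta=M$, and regard $\mathbb R$ as the only flat interval. Conclusion (b) then holds by (MP).

## 6. A partition of the space of minimal cycles

Different plateaus may cross, so we cannot flatten near all of them at once. We will switch the perturbations on and off according to the cycle. In this section we assume:

> **(H)** The connected $g$-minimal surfaces of area at most $A$ have bounded index.

Let $\mathcal K$ be the set of $g$-minimal cycles of mass at most $A$, with the weak topology. Each has at most $A/a_0$ components. By (H) and Lemma 2.1, $\mathcal K$ is a compact metrizable space.

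**Proposition 6.1.** *There is a finite partition of $\mathcal K$ into compact sets $\mathcal K_\alpha$, and for each $\alpha$ a finite, possibly empty, family of disjoint marked slabs, such that:*

> $(*)$ *Each component of each $\mu\in\mathcal K_\alpha$ either is a marked leaf of this family, or is not neutral and misses all its marked leaves.*

*Proof.* **Step 1.** For a plateau $\mathcal P$, let $\mathcal K(\mathcal P)$ be the set of cycles in $\mathcal K$ having a component in $\mathcal P$. We show that it is an intersection of subsets of $\mathcal K$ that are both open and closed.

In type II, $\mathcal K(\mathcal P)$ is closed. It is also open, because by (MP) a connected minimal surface close to a leaf is a leaf.

In type I, fix any marking. Let $U_\delta$ be the open set lying over the component of $J_\delta$ that contains $T$. The sets $\overline{U_\delta}$ decrease to $P$. Consider connected minimal surfaces of area at most $A$ contained in $\overline{U_\delta}$. As $\delta\to0$ they subconverge to minimal surfaces contained in $P$, and these are leaves by (MP). So for small $\delta$ they all have height at most $\omega_1$. By Lemma 5.2(b), they miss $\partial U_\delta$.

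By Lemma 2.1, the set of cycles having a component contained in $U_\delta$ is therefore open and closed. The intersection of these sets over small $\delta$ is $\mathcal K(\mathcal P)$.

**Step 2.** Let $\mathcal C$ be a connected component of $\mathcal K$. By Step 1, all cycles in $\mathcal C$ have components in exactly the same plateaus $\mathcal P_1,\dots,\mathcal P_l$. By Lemma 4.1 the sets $P_i$ are disjoint. By the same lemma, each component of each cycle in $\mathcal C$ either belongs to some $\mathcal P_i$, or is not neutral and misses all the $P_i$. Choose disjoint slabs around these plateaus.

We claim that, if the markings are small enough and $\mu\in\mathcal K$ is close enough to $\mathcal C$, then every component of $\mu$ that meets a marked leaf equals that leaf. Suppose not. Then there are $\mu_n\to\mu\in\mathcal C$ and components $\Sigma_n$ of $\mu_n$ that meet neutral leaves $\Gamma_{t_n}\ne\Sigma_n$, where $\Gamma_{t_n}$ tends to a member of some $\mathcal P_i$. A subsequence of $\Sigma_n$ converges to a component of $\mu$ that meets $P_i$, and hence to a leaf. So $0<\omega(\Sigma_n)\to0$. Since $h(t_n)=h'(t_n)=0$, we have $|h|\le C\omega(\Sigma_n)^2$ on $R(\Sigma_n)$. This contradicts Lemma 5.1.

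Fix such markings. By Lemma 2.2, if $\mu$ is close enough to $\mathcal C$, then every neutral component of $\mu$ is close to a member of some $\mathcal P_i$. Such a component is a neutral leaf over the marking, so it is a marked leaf. Thus $(*)$ holds on a neighbourhood of $\mathcal C$.

**Step 3.** In a compact Hausdorff space, every neighbourhood of a connected component contains a neighbourhood that is open and closed. Cover $\mathcal K$ by finitely many open and closed sets on which $(*)$ holds, and make them disjoint by taking successive differences. ∎

## 7. Removing multiplicity

**Proposition 7.1.** *There is a $g$-minimal surface $\Sigma$, possibly empty, with $|\Sigma|\le A$ and*
$$\operatorname{ind}\Sigma+\operatorname{nul}\Sigma\ge p-10A/a_0 .$$

*Proof.* If (H) fails, there is a connected minimal surface of area at most $A$ and index at least $p$, and we are done. So assume (H), and fix the partition and the slabs of Proposition 6.1.

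**Step 1: the kernel.** Put
$$N=\lfloor10A/a_0\rfloor+1,\qquad q_n=\frac{2}{n^2}\Big(1-\frac nN\Big),\qquad K(\theta)=\sum_{n=1}^{N-1}q_n\cos n\theta .$$
The function $1-K''$ is the Fejér kernel. It is nonnegative, equals $N$ at $0$, and has integral $\pi$ over $[0,\pi]$. Therefore
$$|K'|\le\pi,\qquad K''\le1,\qquad K''(0)=1-N.\tag{7.1}$$

**Step 2: the test functions.** Take $\delta$ small, with $\pm\delta^2$ regular values of $h$ in each of our finitely many type I slabs. For each $\alpha$, let $\varphi_\alpha$ be the sum of the functions $\varphi_\delta$ over the slabs of $\alpha$. Let $D_\alpha$ be the union of the corresponding sets $D_\delta$.

Near each flat interval define two functions $\tau$ and $w$ of $t$ as follows.

* In type I, let the flat interval be $[l,r]$. Let $\tau$ be the affine function with $\tau(l)=-1$ and $\tau(r)=1$. Let $w$ be the one of the four functions $\pm\tau$, $\pm\tau^2/2$ that satisfies
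$$w_\tau=\operatorname{sign}h(l)\ \text{ at }l,\qquad w_\tau=\operatorname{sign}h(r)\ \text{ at }r.$$
* In type II, let $\tau=t$ and $w=0$.

In both cases $|w_{\tau\tau}|\le1$, and the functions $w$ and $\cos n\tau$ are invariant under the deck group. Multiply them by an invariant cutoff function of $t$ that equals $1$ near the flat intervals and has slightly larger support. Summing over the slabs of $\alpha$ gives smooth functions
$$w_\alpha,\ c_{\alpha,1},\dots,c_{\alpha,N-1}$$
on $M$, supported in $D_\alpha$ and bounded by $2$. Near the leaves over every flat interval of $\alpha$, they equal $w$ and $\cos n\tau$. These functions depend on $\delta$, but their number does not.

**Step 3: the nonlocal term.** The sets $\mathcal K_\alpha$ are disjoint and weakly compact. So there is a finite list $f^0$ of smooth functions, bounded by $1$, for which the sets $\{\mu(f^0):\mu\in\mathcal K_\alpha\}$ are disjoint. Choose smooth functions $\chi_\alpha$ with disjoint compact supports, each equal to $1$ near the corresponding set. Neither $f^0$ nor $\chi_\alpha$ depends on $\delta$.

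Let $f$ be the list consisting of $f^0$ and all the functions $\varphi_\alpha/\delta$, $w_\alpha$ and $c_{\alpha,n}$. Its entries are bounded by $2$ for small $\delta$, and its length $k$ is independent of $\delta$. Denote the corresponding coordinates on $\mathbb R^k$ by $y^0$, $x_\alpha$, $z_\alpha$ and $y_{\alpha,n}$. For $\sigma>0$ put
$$\Theta=\sum_\alpha\chi_\alpha(y^0)\Big[\delta x_\alpha+\sigma\Big(z_\alpha-\frac1{8A}\sum_{n=1}^{N-1}q_n\,y_{\alpha,n}^2\Big)\Big].$$
Then $\|\Theta\|_{C^2(Q)}\le C(\delta+\sigma)$. For small $\delta$ and $\sigma$, Proposition 3.1 gives a metric $g_{\delta,\sigma}=e^{s\cdot f}g$ and a $g_{\delta,\sigma}$-minimal cycle $\mu_{\delta,\sigma}$. The cycle has mass at most $A$ and index at most $p+k$, and $s=\nabla\Theta(\mu_{\delta,\sigma}(f))$.

**Step 4: two limits.** For each fixed $\delta$, let $\sigma\to0$ along a subsequence. The metrics converge smoothly to a metric $g_\delta$. By Lemma 2.1, the cycles converge to a $g_\delta$-minimal cycle $\mu_\delta$ with the same bounds on mass and index.

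The conformal exponent of $g_\delta$ is a combination of the $\varphi_\alpha$ with bounded coefficients, plus a combination of the entries of $f^0$ with coefficients $O(\delta)$. By Lemma 5.2, $g_\delta\to g$ in $C^2$. So along a subsequence $\delta\to0$, the cycles $\mu_\delta$ converge to some $\mu_*\in\mathcal K$. From now on $\delta$ and $\sigma$ belong to these subsequences, and $\alpha$ is the index with $\mu_*\in\mathcal K_\alpha$.

For small $\delta$, and then for small $\sigma$, the cutoff $\chi_\alpha$ equals $1$ near $\mu_{\delta,\sigma}(f^0)$, and the other cutoffs vanish there. Consequently
$$g_\delta=e^{\varphi_\alpha}g,\qquad g_{\delta,\sigma}=e^{\sigma\psi_\sigma}g_\delta,\qquad \psi_\sigma=w_\alpha-\frac1{4A}\sum_nq_n\,\mu_{\delta,\sigma}(c_{\alpha,n})\,c_{\alpha,n}.\tag{7.2}$$
Both metrics equal $g$ outside $D_\alpha$. Moreover,
$$\operatorname{rank}D^2\Theta\le N-1\quad\text{near }\mu_{\delta,\sigma}(f).\tag{7.3}$$

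**Step 5: the components of $\mu_\delta$.** We claim that, for small $\delta$, each component of $\mu_\delta$ is of one of two kinds:

1. a leaf over a flat interval;
2. a $g$-minimal surface that misses $D_\alpha$ and is not neutral.

Consider components that meet $D_\alpha$ along a sequence $\delta\to0$. They subconverge to a component of $\mu_*$ that meets a marked leaf. By $(*)$ the limit is that leaf. So their heights tend to zero, and by Lemma 5.2(b) they are eventually of kind 1.

Components that miss $D_\alpha$ are $g$-minimal. Suppose that such components were neutral along a sequence $\delta\to0$. By Lemma 2.2 they would subconverge to a neutral component of $\mu_*$, which is a marked leaf by $(*)$. In type I this leaf lies over the interior of the marking, since $h\ne0$ at its endpoints. So the components would eventually be marked leaves themselves, and hence would lie in $D_\alpha$. This contradiction proves the claim.

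Fix such a $\delta$ for the rest of the proof.

**Step 6: the limiting potential.** Let the components of kind 1 lie at $\tau=\tau_j$, and let $M_j$ be their masses in $\mu_\delta$. Then $M_j\ge a_0$, $\sum M_j\le A$, and
$$\mu_\delta(c_{\alpha,n})=\sum_jM_j\cos n\tau_j.$$
Near each flat interval, $\psi_\sigma$ is a function of $t$ alone. By (7.2), as $\sigma\to0$ it converges smoothly there to
$$\psi=w-\frac1{8A}\sum_jM_j\big[K(\tau-\tau_j)+K(\tau+\tau_j)\big].$$
By (7.1), $|\psi_\tau-w_\tau|\le\pi/4<1$. Hence:
$$\text{at each endpoint of a flat interval, $\psi'$ is nonzero and has the sign of $h$.}\tag{7.4}$$
At the leaf with $\tau=\tau_j$, (7.1) and the inequality $Na_0>10A$ give
$$\psi_{\tau\tau}\ge-1+\frac{M_jN-2A}{8A}>0.\tag{7.5}$$

**Step 7: no component of $\mu_{\delta,\sigma}$ is neutral for small $\sigma$.** Let $S_\sigma$ be components of $\mu_{\delta,\sigma}$ converging to a component $S$ of $\mu_\delta$ as $\sigma\to0$.

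Suppose that $S$ is of kind 2. Then for small $\sigma$ the surface $S_\sigma$ misses $D_\alpha$, so it is $g$-minimal. By Lemma 2.2 it is not neutral.

Suppose that $S=\Gamma_{t_0}$ is of kind 1. Write $g_\delta=\rho_\delta^2dt^2+\gamma^\delta_t$, and let $H^\delta$ be the mean curvature of the leaves in $g_\delta$. Near $t_0$, their mean curvature in $g_{\delta,\sigma}$ is
$$e^{-\sigma\psi_\sigma/2}\big(H^\delta+\sigma\rho_\delta^{-1}\psi_\sigma'(t)\big).\tag{7.6}$$

The point $t_0$ cannot be an endpoint of its flat interval. If it were, then near $t_0$ the function $H^\delta$ would be zero or have the sign of $h(t_0)$, by Lemma 5.2(a). By (7.4), the quantity (7.6) would then have one strict sign on a fixed neighbourhood of $t_0$, for all small $\sigma$. This contradicts (MP) for $S_\sigma$.

So $t_0$ is an interior point, and $H^\delta=0$ near $t_0$. By (7.5), $\psi_\sigma''>0$ on a fixed neighbourhood of $t_0$ for small $\sigma$. Write $R(S_\sigma)=[t_1,t_2]$. Then (MP) gives
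$$\psi_\sigma'(t_2)\le0\le\psi_\sigma'(t_1).$$
Thus $t_1=t_2$, and $S_\sigma$ is a leaf at which $\psi_\sigma'=0$.

Differentiate (7.6) in $t$ at this leaf. We find that the normal speed $\rho_{\delta,\sigma}>0$ of the foliation satisfies $-\mathcal L\rho_{\delta,\sigma}>0$, where $\mathcal L$ is now the Jacobi operator for $g_{\delta,\sigma}$. Hence the lowest eigenvalue of $-\mathcal L$ on $\hat S_\sigma$ is positive. So $S_\sigma$ is not neutral, and its index and nullity are both zero.

**Step 8: conclusion.** Fix a small $\sigma$. By Step 7, (7.3) and Proposition 3.1,
$$\operatorname{ind}\mu_{\delta,\sigma}+\operatorname{nul}\mu_{\delta,\sigma}\ge p-(N-1)\ge p-10A/a_0 .$$
The strictly stable leaves found in Step 7 contribute nothing to the left side. Let $\Sigma$ be the union of the other components. It misses the closed set $D_\alpha$, so $g_{\delta,\sigma}=g$ near $\Sigma$. Thus $\Sigma$ is $g$-minimal, its area is at most $A$, and its index and nullity are the same in both metrics. ∎

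## 8. Proofs of the theorems

*Proof of Theorem B.* The constants $C_1$ and $a_0$ depend only on $(M,g)$. Proposition 7.1 gives a minimal surface $\Sigma_p$ with
$$|\Sigma_p|\le4C_1p^{1/3},\qquad\operatorname{ind}\Sigma_p+\operatorname{nul}\Sigma_p\ge p-\frac{40C_1}{a_0}\,p^{1/3}.$$
Summing (2.1) over its components gives $b(\Sigma_p)\ge p/C$ for large $p$, with $C=C(M,g)$. ∎

*Proof of Theorem A.* Given a large $A$, let $p=\lfloor(A/4C_1)^3\rfloor$. Then $|\Sigma_p|\le A$ and $b(\Sigma_p)\ge c_1A^3$, with $c_1=c_1(M,g)>0$. Both area and $b$ are additive over components. So some component $\Sigma$ of $\Sigma_p$ satisfies
$$b(\Sigma)\ge c_1A^2|\Sigma|\ge c_1a_0A^2.$$
By (2.2), $1+\operatorname{ind}\Sigma\ge c_1A^2/C$. The theorem follows after decreasing the constant. ∎

## References

[BBN] H. Bray, S. Brendle, A. Neves, *Rigidity of area-minimizing two-spheres in three-manifolds*, Comm. Anal. Geom. 18 (2010).

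[Can] R. Caniato, *Topology, Morse index, and area of minimal surfaces in three-manifolds*, arXiv:2609.32001.

[Car] A. Carlotto, *Generic finiteness of minimal surfaces with bounded Morse index*, Ann. Sc. Norm. Super. Pisa 17 (2017).

[CKM] O. Chodosh, D. Ketover, D. Maximo, *Minimal hypersurfaces with bounded index*, Invent. Math. 209 (2017).

[CM] O. Chodosh, C. Mantoulidis, *Minimal surfaces and the Allen–Cahn equation on 3-manifolds: index, multiplicity, and curvature estimates*, Ann. of Math. 191 (2020).

[CoM] T. Colding, W. Minicozzi, *A Course in Minimal Surfaces*, Amer. Math. Soc., 2011.

[CS] A. C.-P. Chu, D. Stern, *Minimal surface doublings and electrostatics for Schrödinger operators*, arXiv:2509.18630.

[EM] N. Ejiri, M. Micallef, *Comparison between second variation of area and second variation of energy of a minimal surface*, Adv. Calc. Var. 1 (2008).

[Ga] P. Gaspar, *The second inner variation of energy and the Morse index of limit interfaces*, J. Geom. Anal. 30 (2020).

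[GG] P. Gaspar, M. Guaraco, *The Allen–Cahn equation on closed manifolds*, Calc. Var. PDE 57 (2018).

[Gu] M. Guaraco, *Min–max for phase transitions and the existence of embedded minimal hypersurfaces*, J. Differential Geom. 108 (2018).

[HT] J. Hutchinson, Y. Tonegawa, *Convergence of phase interfaces in the van der Waals–Cahn–Hilliard theory*, Calc. Var. PDE 10 (2000).

[L+] Y. Liu, T. Luo, K. Wang, J. Wei, Y. Wei, K. Wu, *Sheeting property and rigidity for stable solutions to the Allen–Cahn equation*, arXiv:2610.08499.

[Li] Y. Li, *On the existence of minimal hypersurfaces with arbitrarily large area and Morse index*, arXiv:2001.07689.

[LZ] H. Li, X. Zhou, *Existence of minimal surfaces of arbitrarily large Morse index*, arXiv:1504.00970.

[MN] F. C. Marques, A. Neves, *Morse index of multiplicity one min-max minimal hypersurfaces*, Adv. Math. 378 (2021).

[MP] A. Marino, G. Prodi, *Metodi perturbativi nella teoria di Morse*, Boll. Un. Mat. Ital. 11 (1975).

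[MS] J. Michael, L. Simon, *Sobolev and mean-value inequalities on generalized submanifolds of $\mathbb R^n$*, Comm. Pure Appl. Math. 26 (1973).

[MZ] L. Mazurowski, X. Zhou, *Infinitely many half-volume constant mean curvature hypersurfaces via min-max theory*, preprint, 2024.

[Sc] R. Schoen, *Estimates for stable minimal surfaces in three-dimensional manifolds*, Ann. of Math. Stud. 103, 1983.

[Sh] B. Sharp, *Compactness of minimal hypersurfaces with bounded index*, J. Differential Geom. 106 (2017).

[So1] A. Song, *Existence of infinitely many minimal hypersurfaces in closed manifolds*, Ann. of Math. 197 (2023).

[So2] A. Song, *Morse index, Betti numbers, and singular set of bounded area minimal hypersurfaces*, Duke Math. J. 172 (2023); arXiv:1911.09166.

[SS] J. Stevens, A. Sun, *Existence of minimal hypersurfaces with arbitrarily large area and possible obstructions*, arXiv:2112.02389.

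[TW] Y. Tonegawa, N. Wickramasekera, *Stable phase interfaces in the van der Waals–Cahn–Hilliard theory*, J. Reine Angew. Math. 668 (2012).

[WZ] Z. Wang, X. Zhou, *Min-max minimal hypersurfaces with higher multiplicity*, arXiv:2201.06154.

[Zh] X. Zhou, *On the multiplicity one conjecture in min-max theory*, Ann. of Math. 192 (2020).
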